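\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Zd{\mathbb Z^d}
\def\E{\mathbb E}\def\P{\mathbb P}\def\L{\mathcal L}\def\D{\mathcal D}
\def\vfi{\varphi}\def\eps{\varepsilon}\def\hh{\mathsf h}\def\zz{\mathsf z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\title{Invariant measures of zero range processes without attractiveness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the zero range process on $\N^{\Zd}$, $d\ge1$, with a finite range
jump kernel, symmetric or not, and with jump rates that have a finite positive
limit. The rates need not be monotone, so that condensing models are included.
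We prove that every invariant probability measure with bounded density is a
mixture of the homogeneous product measures. Neither attractiveness of the
dynamics nor translation invariance of the measure is assumed. In dimension one,
and for recurrent kernels, the bound on the density is not needed. The proof
combines an entropy inequality on the level sets of the Green function with a
maximum principle for the mass seen along a random path.
\end{abstract}
\maketitle

\section{Introduction}

In the zero range process (ZRP) of Spitzer \cite{Sp}, a site holding $n$
particles sends one of them, at rate $g(n)$, to a site chosen with a kernel $p$.
On $\Zd$ this dynamics has a one-parameter family of invariant product measures.
The first question of its ergodic theory is whether it has other stationary
states.

\medskip
The known classifications rest on attractiveness, that is, on $g$ being
nondecreasing. Under this assumption Andjel \cite{An} described all invariant
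measures when $p$ is recurrent, and when $p$ is a nearest neighbour walk on $\Z$
and $g$ is bounded. Fajfrov\'a, Gobron and Saada \cite{FGS} found the product
invariant measures of dynamics with multiple jumps. In attractive cases they
showed that these generate all the translation invariant stationary states.
Extremality of the product measures is known in great generality \cite{Se,Kr},
but it does not exclude other invariant measures. For asymmetric exclusion,
stationary states that are not translation invariant have been studied by
coupling, on $\Z$ \cite{BLM} and on ladders \cite{ABBS}; see \cite{BL} for the
problem in higher dimensions.

\medskip
Attractiveness leaves out the zero range processes that condense, such as the
model $g(n)=1+b/n$ of \cite{Ev,GSS}. Indeed a condensing ZRP is never attractive
(\cite[Section 6.3]{FGS}; see \cite{RCG} for a general result). The classical
substitute for coupling is relative entropy, used in \cite{Ho} for translation
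invariant measures and in \cite{HS} for reversible spin systems in dimension at
most two. It requires the entropy entering a large box through its boundary to
be negligible. This is not given when $d\ge3$, nor in any dimension when there is
a drift.

\medskip
Our main result, Theorem \ref{th:main}, dispenses with attractiveness and with
translation invariance at the same time, in every dimension and for every drift:
an invariant measure with bounded density is a mixture of product measures. To
our knowledge it is new already for the totally asymmetric condensing ZRP on
$\Z$, where we need no assumption on the measure.

The proof has two parts. First, the entropy balance integrated over the level
sets of the Green function has boundary terms of a favourable sign. Hence almost
no entropy is produced far upstream from the origin. This still allows slow
density waves to come from infinity and to break near the origin, and the second
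part excludes them. The mass accumulated along a random path obeys an approximate
Hamilton--Jacobi equation. Where no entropy is produced there are no shocks, so
this equation can be tested both at maxima and at minima, in the spirit of
viscosity solutions \cite{CL}. This determines the profile upstream from the flux
at the origin. No convexity of the flux is needed. We borrow two tools:
forward--backward martingales \cite{LZ,KV}, and the Stein equation of a birth and
death chain \cite{BX}.

\medskip
Section \ref{s-model} describes the model. Section \ref{s-inv} states the theorem
and reduces it to three propositions, which are proved in Section \ref{s-proofs}.
Section \ref{s-cond} applies it to condensation. Two random walk estimates are
collected in Section \ref{s-app}.

\section{The model}\label{s-model}

\subsection{Description}
Let $\N=\{0,1,\dots\}$. Let $p(x,y)=p(y-x)$, where $p(\cdot)$ is a probability on
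$\Zd$ whose support is finite and generates $\Zd$ as a group. Totally asymmetric
kernels are allowed. The drift is $m=\sum_zzp(z)$. The rates satisfy
\begin{equation}\label{rates}
g(0)=0,\qquad g(n)>0\ \text{ for } n\ge1,\qquad
\lim_{n\to\infty}g(n)=\vfi_c\in(0,\infty).
\end{equation}
We write $g_x=g(\eta(x))$, and $\bar g_B=|B|^{-1}\sum_{x\in B}g_x$ for a finite
set $B$. The generator is
\[
\L f(\eta)=\sum_{x,y}p(x,y)\,g_x\,\bigl(f(\eta-\delta_x+\delta_y)-f(\eta)\bigr).
\]
With $\bar\N=\N\cup\{\infty\}$, $g(\infty)=\vfi_c$ and $\infty\pm1=\infty$, it
defines a Feller process on the compact space $\bar\N^{\Zd}$
\cite[Chapter I]{Li}, which preserves $\N^{\Zd}$. We denote by $\mathcal I$ the
set of its invariant probability measures on $\N^{\Zd}$. They are characterized
by $\mu(\L f)=0$ for all bounded cylinder functions $f$. By truncation, this
identity extends to cylinder functions with bounded increments
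$\nabla_xf(\eta)=f(\eta+\delta_x)-f(\eta)$.

\subsection{Product measures}
Put $g(n)!=g(1)\cdots g(n)$ and $Z_\vfi=\sum_{n\ge0}\vfi^n/g(n)!$. This series
has radius of convergence $\vfi_c$. When $Z_\vfi<\infty$, the product measure
$\nu_\vfi$ with marginals $\nu_\vfi(n)=\vfi^n/(Z_\vfi\,g(n)!)$ belongs to
$\mathcal I$. Its density $R(\vfi)=\vfi Z'_\vfi/Z_\vfi$ is strictly increasing
and analytic on $(0,\vfi_c)$. The critical density is
$\rho_c=R(\vfi_c-)\le\infty$. Note that
\begin{equation}\label{nonaffine}
R\text{ is affine on no interval.}
\end{equation}
Otherwise $Z_\vfi$ would be an exponential function of $\vfi$, contrary to
$\vfi_c<\infty$.

\section{Invariant measures}\label{s-inv}

\subsection{Main result}

\begin{theorem}\label{th:main}
Assume \eqref{rates}, and let $\mu\in\mathcal I$ satisfy
\begin{equation}\label{dens}
\sup_{x\in\Zd}\mu(\eta(x))<\infty .
\end{equation}
Then $\mu=\int\nu_\vfi\,\kappa(d\vfi)$ for a unique probability measure $\kappa$
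on $\{\vfi\ge0:Z_\vfi<\infty\}$. In particular $\mu$ is translation invariant.
If $d=1$, or if $d=2$ and $m=0$, this holds for every $\mu\in\mathcal I$, without
\eqref{dens}.
\end{theorem}

\begin{remark}
We do not know whether \eqref{dens} can be removed for transient kernels in
dimension $d\ge2$. It is not a uniform integrability condition, so it allows a
positive fraction of the mass to sit on rare, arbitrarily high piles.
\end{remark}

\subsection{Palm measures and entropy production}
Replacing $p$ by $(p+\delta_0)/2$ only changes the time scale, so we assume
$p(0)>0$. The \emph{Palm measures} of a probability measure $\mu$ are defined by
\[
A_x(f)=\int g_x\,f(\eta-\delta_x)\,d\mu(\eta).
\]
They characterize mixtures of product measures, through the following statement
of de Finetti type (compare \cite{Ge}).

\begin{proposition}\label{p-finetti}
Let $\bar\mu$ be a probability measure on $\bar\N^{\Zd}$ whose Palm measures do
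not depend on $x$. There is a random variable $\Phi\in[0,\vfi_c]$ such that
$A_x=\Phi\bar\mu$, and $\bar\mu((\bar g_B-\Phi)^2)\le C/|B|$ for all finite $B$.
Given $\Phi$, the configuration has law $\nu_\Phi$ if $\Phi<\vfi_c$ or if
$\bar\mu(\N^{\Zd})=1$. If $\Phi=\vfi_c$, its law stochastically dominates
$\nu_a$ for all $a<\vfi_c$.
\end{proposition}

Now let $\mu\in\mathcal I$. For a function $F$ on $\Zd$ put
$\D F(x)=\sum_yp(y,x)F(y)-F(x)$. Invariance reads
\begin{equation}\label{stat}
\sum_x(\D A)_x(\nabla_xf)=0 .
\end{equation}
Taking $f=\eta(x)$ shows that $x\mapsto\mu(g_x)$ is a bounded harmonic function.
By the Choquet--Deny theorem it is a constant $c$, the \emph{flux} of $\mu$. If
$c=0$ then $\mu=\nu_0$, so we assume $c>0$.

For $\Lambda\subset\Zd$, let $\mathcal F_\Lambda$ be generated by
$(\eta(x):x\in\Lambda)$. For measures $A,A'$ of mass $c$, let
$H_\Lambda(A|A')=\int\log(dA/dA')\,dA$, computed on $\mathcal F_\Lambda$. It is
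nonnegative, nondecreasing in $\Lambda$, and continuous along increasing
sequences of sets. The \emph{entropy production} in $\Lambda$ is
\[
\sigma(\Lambda)=\sum_{z\in\Lambda}\sum_yp(y,z)H_\Lambda(A_y|A_z).
\]
Let $w_k(x)=p^{k}(x,0)$. This is the law after $k$ steps of the reversed walk,
which has drift $-m$. Put
\[
u_k=\sum_{i<k}w_i,\qquad G=\sum_{i\ge0}w_i,\qquad
\bar u_n=\frac1n\sum_{k=n}^{2n-1}u_k,\qquad
\omega_n=\frac1n\sum_{k=n}^{2n-1}w_k,
\]
\[
\mathcal E_n=\sum_y\omega_n(y)\,
\mu\Bigl(\bigl|\mu\bigl(g_y\,\big|\,\mathcal F_{\{\bar u_n>\bar u_n(y)\}}\bigr)-c\bigr|\Bigr).
\]

\begin{proposition}\label{p-entropy}
We have $\displaystyle\int_0^\infty\sigma(\{G>s\})\,ds\le
\frac{\|g\|_\infty}{c}\liminf_{n\to\infty}\mathcal E_n<\infty$.
\end{proposition}

\begin{proposition}\label{p-upstream}
Assume that $p$ is transient and that $\mu$ is ergodic for the dynamics. If
$d\ge2$, assume also
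\begin{equation}\label{dens2}
\liminf_{n\to\infty}\frac1n\sum_xu_{2n}(x)\,\mu(\eta(x))<\infty .
\end{equation}
Then $\liminf_n\mathcal E_n=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{p-finetti} it suffices to show that $A_x$ does not depend on
$x$; then $\kappa$ is necessarily the law of $\Phi$. If $p$ is recurrent, then
$G\equiv\infty$, and Proposition \ref{p-entropy} gives $\sigma(\Zd)=0$, which is
enough.

Let $p$ be transient. Under \eqref{dens}, Fatou's lemma shows that almost every
ergodic component of $\mu$ satisfies \eqref{dens2}, together with all its
translates. Since $A_x$ is linear in $\mu$, we may assume that $\mu$ is such a
component (any ergodic component if $d=1$). Propositions \ref{p-entropy} and
\ref{p-upstream}, applied to the translates of $\mu$, give $\sigma(\Lambda)=0$
for every translate $\Lambda$ of $\{G>0\}$. Every finite set lies in such a
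translate. Hence $A_y=A_z$ whenever $p(y,z)>0$, and therefore for all $y,z$.
\end{proof}

\section{Proofs for Section \ref{s-inv}}\label{s-proofs}

\subsection{Proofs of Propositions \ref{p-finetti} and \ref{p-entropy}}

\begin{proof}[Proof of Proposition \ref{p-finetti}]
For $x\ne y$ we have $\bar\mu(g_xg_y)=A_x(g_y)=A_y(g_x)$, so this number does not
depend on the pair. Expanding the square gives
\begin{equation}\label{cauchy}
\bar\mu\bigl((\bar g_B-\bar g_{B'})^2\bigr)\le C/|B|+C/|B'|.
\end{equation}
Thus $\bar g_B$ converges in $L^2$, as $|B|\to\infty$, to a tail measurable
variable $\Phi$. For a bounded cylinder function $f$, averaging
$A_x(f)=\bar\mu(g_yf)$ over distant sites $y$ yields $A_x=\Phi\bar\mu$. The
conditional law $P$ of $\eta(x)$ given the other coordinates therefore satisfies
\[
g(j+1)P(j+1)=\Phi P(j)\quad(j\in\N),\qquad \vfi_cP(\infty)=\Phi P(\infty).
\]
So $P(\N)>0$ forces $Z_\Phi<\infty$, with $P$ proportional to $\nu_\Phi$ on $\N$,
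and $P(\infty)>0$ forces $\Phi=\vfi_c$. The assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-entropy}]
Put $e_\Lambda(y)=H_\Lambda(A_y|c\mu)$ and $pu(y)=\sum_zp(y,z)u(z)$.

\smallskip\noindent{\bf Step 1.} We show that for finite $\Lambda$, with
$0\cdot\infty=0$,
\begin{equation}\label{balance}
\sigma(\Lambda)=\sum_y(p1_\Lambda-1_\Lambda)(y)\,e_\Lambda(y).
\end{equation}
We regard all measures as mass functions on $\N^\Lambda$. Let $A_x^*=A_x$ for
$x\in\Lambda$, and let $A_x^*=c\mu$, $\delta_x=0$ for $x\notin\Lambda$. The
function
\[
f(\eta)=\log\Bigl(\mu(\eta)\prod_{x\in\Lambda}c^{-\eta(x)}g(\eta(x))!\Bigr)
\]
satisfies $f(\eta+\delta_z)-f(\eta+\delta_y)=\log(A_z^*/A_y^*)(\eta)$. Both values
of $f$ are finite when $p(y,z)A_y(\eta)>0$, because by invariance no probability
flows into a state of mass zero. Apply \eqref{stat} to $(f\wedge k)\vee(-k)$ and
let $k\to\infty$. The positive and negative parts of the increments converge
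monotonically. The positive parts are summable, since $A_y\le CA_y^*$ gives
$A_y\log^+(A_z^*/A_y^*)\le CA_z^*$. Hence
\[
\sum_{y,z}p(y,z)\sum_\eta A_y(\eta)\log\frac{A_z^*(\eta)}{A_y^*(\eta)}=0,
\]
with absolute convergence. The inner sum is $-H_\Lambda(A_y|A_z)$ if
$y,z\in\Lambda$. It is $e_\Lambda(y)-H_\Lambda(A_y|A_z)$ if only $z$ is in
$\Lambda$, and $-e_\Lambda(y)$ if only $y$ is. This is \eqref{balance}.

\smallskip\noindent{\bf Step 2.} Let $u\ge0$ have finite support. Put
$\Lambda_s=\{u>s\}$ and $e^*(y)=e_{\Lambda_{u(y)}}(y)$. If $s<u(y)$, then
$(p1_{\Lambda_s}-1_{\Lambda_s})(y)\le0$ and $e_{\Lambda_s}(y)\ge e^*(y)$. If
$s\ge u(y)$, both inequalities are reversed. In either case, replacing
$e_{\Lambda_s}(y)$ by $e^*(y)$ can only increase the right side of
\eqref{balance}. Integrating in $s$,
\[
\int_0^\infty\sigma(\{u>s\})\,ds\le\sum_y(pu-u)(y)\,e^*(y).
\]
Since $y\notin\Lambda_{u(y)}$, we have, with
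$Q=\mu(g_y|\mathcal F_{\Lambda_{u(y)}})$,
\[
0\le e^*(y)=\mu(Q\log(Q/c))\le c^{-1}\|g\|_\infty\,\mu(|Q-c|).
\]
Take $u=\bar u_n$, for which $pu-u=\omega_n-\delta_0$, and use
$\bar u_n\uparrow G$.
\end{proof}

\subsection{A random path far upstream}\label{ss-path}
The rest of this section proves Proposition \ref{p-upstream}. We assume $d\ge2$
until Subsection \ref{ss-one}. We let $n\to\infty$ along a sequence on which the
expression in \eqref{dens2} is bounded, and $o(1)$ refers to this limit, all
other parameters being fixed. Constants may depend on $p$, $g$ and $\mu$. We
write $\partial_iF(x)=F(x+e_i)-F(x)$, where the $e_i$ are the unit vectors.

Let $V_n=n^{d/2}$ if $m=0$ and $V_n=n^{(d+1)/2}$ otherwise. Thus $n/V_n\to0$. Put
\[
U_K=\{x:\ |x+tm|\le K\sqrt n\ \text{ for some } t\in[n,Kn]\}.
\]
By the local limit theorem \eqref{llt}, $\omega_n\le C/V_n$. Moreover, for each
$K$ there is $\kappa_K\in(0,K^{-d}]$ such that, for large $n$,
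\[
U_{K+1}\subset\Lambda:=\{G>s_n\},\qquad\text{where } s_n=\kappa_Kn/V_n .
\]
Since $s\mapsto\sigma(\{G>s\})$ is nonincreasing and integrable,
$s_n\sigma(\Lambda)\to0$. Let $\hh(x)$ be the sum over $i$ of the squared
Hellinger distances between $A_x$ and $A_{x+e_i}$ on $\mathcal F_\Lambda$.
Relative entropy dominates the squared Hellinger distance, and the support of $p$
generates $\Zd$. So $\sum_{U_K}\hh\le C\sigma(\Lambda)$. We can therefore let
$K=K_n\to\infty$ so slowly that $K\le\log n$, $U_{K+1}\subset\Lambda$ and
\begin{equation}\label{small}
K^{d+3}\,\frac n{V_n}\sum_{x\in U_K}\hh(x)\longrightarrow0 .
\end{equation}
This fixes $K$, $s_n$ and $\Lambda$. We set $T=\lfloor\sqrt K\rfloor n$.

Let $q$ be the law of the coordinatewise integer part of $-\lambda m+\mathsf U$,
with $\mathsf U$ uniform on $[-1,2)^d$. Its mean is $-\lambda m$. We take
$\lambda=1$ if $m=0$. Otherwise we take $\lambda$ so large that $z\cdot m<0$ on
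the support of $q$. Independently of $\eta\sim\mu$, choose $k$ uniformly in
$\{n,\dots,2n-1\}$ and $X_0$ with law $w_k$, and run a random walk
$X_0,\dots,X_T$ with step law $q$. If $m\ne0$ this path is self-avoiding. Let
$l(x)$ be its number of visits to $x$. By transience $l(x)$ has geometric tails,
and $\E\sum_xl(x)^3\le CT$.

With probability $1-o(1)$, the path stays in $U_{K-1}$ and $\max l\le T^{1/4}$.
We condition on this event from now on. This changes probabilities by $o(1)$, and
at most doubles expectations of nonnegative variables. Since
$\P(X_j=x)\le C/V_n$, \eqref{small} gives
\begin{equation}\label{pathsmall}
\E\sum_{j\le T}\hh(X_j+y)\longrightarrow0\qquad\text{for each } y\in\Zd .
\end{equation}
The path is tied to the origin by the function $v=(u_k-s_n)^+$. It is supported
in $\Lambda$, and satisfies $v\le G(0)$ and $\sum v\le2n$. For fixed $j$, the law
of $X_j$ is within $o(1)$ of $\omega_n$ in total variation, and
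$\omega_n\le u_{2n}/n$. So by \eqref{dens2},
\begin{equation}\label{inner}
\frac1T\sum_xv(x)\eta(x)\to0,\qquad \frac{\eta(X_j)}T\to0\quad(j\text{ fixed}),
\qquad\text{in probability.}
\end{equation}
This is our only use of the bound on the density.

\subsection{The local fugacity}
The density of $A_x$ with respect to $\mu$ need not be bounded, so we first blur
the configuration. Let $\xi(x)$, $x\in\Zd$, be i.i.d.\ and independent of all the
above, with $\P(\xi(x)=j)=(1-\theta)\theta^j$ for $j\in\N$. The constant
$\theta\in(0,e^{-2}]$ is fixed below. Put $\zeta=\eta-\xi$. Functions of $\zeta$
will always depend on $\zeta|_\Lambda$ only. Define $F(x)=F(x,\zeta)$ by
\begin{equation}\label{defF}
\E[F(x)f(\zeta)]=\E[g_x\,f(\zeta-\delta_x)]\qquad\text{for all bounded } f.
\end{equation}
Then $0\le F\le\|g\|_\infty/\theta$ and $\E F(x)=c$. Blurring decreases Hellinger
distances, so $\E(\partial_iF(x))^2\le C\hh(x)$. Applying \eqref{stat} for fixed
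$\xi$, we get for cylinder functions with bounded increments
\begin{equation}\label{statF}
\E\sum_x\D F(x)\,\nabla_xf(\zeta)=0 .
\end{equation}
Here $f$ may also depend on $k$ and on the path, which are independent of $F$.
The next lemma says that $\D$ acts along the path as a one-dimensional
difference.

\begin{lemma}\label{l-path}
The following quantities tend to $0$ in $L^1$.
\begin{itemize}
\item[(a)] $\sum_{j\le T}(F(X_j+y)-F(X_j))^2$, for each $y\in\Zd$.
\item[(b)] $\max_{j\le T}\bigl|\lambda\sum_{i<j}\D F(X_i)-F(X_j)+F(X_0)\bigr|$;
and also $\max_{j\le T}|F(X_j)-F(X_0)|$ if $m=0$.
\item[(c)] $\sum_xv(x)\D F(x)-F(X_0)+F(0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{pathsmall}.

(b) Let $\D_qF(x)=\sum_zq(z)F(x+z)-F(x)$. For fixed $\zeta$ and for the
unconditioned path, $F(X_j)-F(X_0)-\sum_{i<j}\D_qF(X_i)$ is a martingale. Stop it
when the path leaves $U_{K-1}$. By Doob's inequality its maximum has second
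moment at most $CTV_n^{-1}\sum_{U_K}\hh=o(1)$.

The kernel of $\lambda\D-\D_q$ has finite support, zero mass and zero first
moment. This operator is thus a finite linear combination of translates of second
differences. Hence $(\lambda\D-\D_q)F=\sum_i\partial_iH_i$, where each $H_i$ is a
finite linear combination of translates of first differences of $F$. We may set
$H_i=0$ outside $U_{K-1/2}$. Lemma \ref{l-kv} then bounds the second moment of
$\max_j|\sum_{i<j}(\lambda\D-\D_q)F(X_i)|$ by the same quantity $o(1)$. If $m=0$
the argument applies to $\D_q$ itself.

(c) We have $\sum v\,\D F=\sum w'F-F(0)$, where $w'=pv-v+\delta_0$. Since
$pv\ge(pu_k-s_n)^+\ge v-\delta_0$, the measure $w'$ is a probability. It equals
$w_k$ at each $y$ such that $u_k>s_n$ on $y+\operatorname{supp}p$. By \eqref{llt}
and $s_n=o(n/V_n)$, these sites have $w_k$-mass $1-o(1)$. So we may replace $w'$
by $w_k$.

Let $Q_k\subset U_K$ be the cube of side $K\sqrt n/d$ centred at $-km$. Then
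$w_k(Q_k)\to1$. By $w_k\le Cn^{-d/2}$ and the Poincar\'e inequality,
\[
\E\sum_{x,y\in Q_k}w_k(x)w_k(y)(F(x)-F(y))^2\le CK^{d+2}n^{1-d/2}\sum_{Q_k}\hh
\]
for each $k$. A given site lies in $Q_k$ for a fraction at most $CKn^{d/2}/V_n$
of the values of $k$. Average over $k$ and use \eqref{small}.
\end{proof}

Let $J$ be uniform on $\{1,\dots,T\}$ and independent of everything else. Passing
to a subsequence, the law of $\eta(X_J+\cdot)$ converges weakly on $\bar\N^{\Zd}$
to some $\bar\mu$. By \eqref{pathsmall}, Proposition \ref{p-finetti} applies to
$\bar\mu$, and $\bar\mu(\Phi)=c$. Our goal is the following.

\begin{proposition}\label{p-const}
$\Phi=c$ holds $\bar\mu$-almost surely.
\end{proposition}

Since $\Phi\le\vfi_c$, this is clear unless $c<\vfi_c$. We assume $c<\vfi_c$
until the end of Subsection \ref{ss-osc}, and fix a compact interval
$I\subset(0,\vfi_c)$ with $c$ in its interior.

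We now relate $F$ to the mass. For $a\in I$ put
\[
b_a(j)=\frac1{a\,\nu_a(j)}\sum_{i>j}(i-R(a))\nu_a(i)\quad(j\ge0),\qquad
b_a(j)=1+|j|\quad(j<0).
\]
This positive function solves the Stein equation
\begin{equation}\label{stein}
g(j)b_a(j-1)-a\,b_a(j)=j-R(a),\qquad j\in\N .
\end{equation}
By \eqref{rates} and dominated convergence, $b_a(j)/j\to1/(\vfi_c-a)$ as
$j\to+\infty$, uniformly on $I$. Let
$t_a(j)=(b_a(j)-\theta b_a(j-1))/(1-\theta)$, so that
$\E\,t_a(j-\xi(0))=b_a(j)$. We fix $\theta$ so small that, uniformly on $I$,
\begin{equation}\label{tbounds}
C^{-1}(1+|j|)\le t_a(j)\le C(1+|j|),\qquad
\lim_{|j|\to\infty}t_a(j+1)/t_a(j)=1 .
\end{equation}
Put $\alpha(a)=R(a)-\E\xi(0)$. Call a function $W\ge0$ of $\zeta$
\emph{$\gamma$-stable} if adding one particle at any site changes $W$ by a factor
in $[e^{-\gamma},e^{\gamma}]$.

\begin{lemma}\label{l-stein}
For each $\gamma\in(0,1/2]$ there is $\delta>0$ with the following property. Let
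$x_1,\dots,x_r\in\Lambda$, no site occurring more than $\delta r$ times, and let
$a_1,\dots,a_r\in I$. Put $t_i=t_{a_i}(\zeta(x_i))$ and $D=\sum_it_i$. For every
bounded $\gamma$-stable $W$,
\[
\Bigl|\,\E\Bigl[W\sum_i\frac{t_i}D\,(F(x_i)-a_i)\Bigr]
-\E\Bigl[\frac WD\sum_i(\zeta(x_i)-\alpha(a_i))\Bigr]\Bigr|\le C\gamma\,\E W .
\]
\end{lemma}

\begin{proof}
By \eqref{tbounds}, $D\ge r/C$. For any $\eps>0$, adding a particle changes $D$
by at most $\eps D+C_\eps\delta r$. So $f=W/D$ is $2\gamma$-stable if $\delta$ is
small. Fix $x=x_i$ and $a=a_i$. By \eqref{defF}, the $i$th term of the difference
is
\[
\E\bigl[f(\zeta-\delta_x)\,g_x\,t_a(\zeta(x)-1)
-f(\zeta)\bigl(a\,t_a(\zeta(x))+\zeta(x)-\alpha(a)\bigr)\bigr].
\]
Replace both values of $f$ by $f^\circ=f(\zeta+\xi(x)\delta_x)$, which does not
depend on $\xi(x)$. After averaging over $\xi(x)$, the result vanishes by
\eqref{stein}. The error is at most
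\[
C\,\E\bigl[f^\circ(e^{2\gamma(\xi(x)+1)}-1)(1+\eta(x)+\xi(x))\bigr]
\le C\gamma\,\E[f^\circ(1+\eta(x))]\le C\gamma\,\E[f\,t_i].
\]
The last inequality is obtained by restricting to $\xi(x)=0$. Sum over $i$.
\end{proof}

\subsection{A maximum principle}
Given levels $a_i\in I$, put
\[
S_j=\lambda\sum_{i<j}\bigl(\zeta(X_i)-\alpha(a_i)\bigr),\qquad 0\le j\le T .
\]
If $m\ne0$, define for small $\beta\ne0$
\[
\Psi=\frac1\beta\log\sum_{j=0}^Te^{\beta S_j},\qquad \pi_j=e^{\beta(S_j-\Psi)} .
\]
This is a smoothed maximum of $S$ for $\beta>0$, and a smoothed minimum for
$\beta<0$. Since the path is self-avoiding, $\pi_j$ is $\lambda|\beta|$-stable,
and
\[
\nabla_{X_i}\Psi=\lambda\,\psi\Bigl(\sum_{j>i}\pi_j\Bigr),\qquad
\psi(t)=\frac{\log(1+(e^{\beta\lambda}-1)t)}{\beta\lambda}.
\]
We have $\psi(0)=0$, $\psi(1)=1$ and $\psi'=1+O(\beta)$. Therefore
$\nabla_{X_i}\Psi=\lambda\sum_{j>i}\tilde\pi_j$ for a probability vector
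$\tilde\pi_j=(1+O(\beta))\pi_j$. Lemma \ref{l-path}(b) gives, in $L^1$,
\begin{equation}\label{dPsi}
\sum_x\D F(x)\nabla_x\Psi=\sum_j\pi_jF(X_j)-F(X_0)+O(\beta)+o(1).
\end{equation}
If $m=0$ we take instead $\Psi=S_T$ and $\pi=\delta_T$. Then \eqref{dPsi} holds
without the term $O(\beta)$.

The next lemma says that the fugacity equals $a_j$ at an interior extremum $j$ of
$S$, and gives an inequality at the endpoints.

\begin{lemma}\label{l-max}
Let $m\ne0$, let $\beta\ne0$ be small, and let $\varsigma$ be its sign. There is
$r=r(\beta)$ such that, if $|a_{i+1}-a_i|\le r^{-2}$ for all $i$ and $Y\in[0,1]$
is $|\beta|$-stable,
\[
\varsigma\,\E\Bigl[Y\sum_{j\ge r}\pi_j(F(X_j)-a_j)\Bigr]\ge-C|\beta|-o(1),\qquad
\varsigma\,\E\Bigl[Y\sum_{j\le T-r}\pi_j(F(X_j)-a_j)\Bigr]\le C|\beta|+o(1).
\]
\end{lemma}

\begin{proof}
Take $r\ge\beta^{-2}$ so large that Lemma \ref{l-stein} applies to $r$ distinct
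sites with $\gamma=(1+\lambda)|\beta|$. Use it with $W=Y\pi_j$ and the sites
$X_i$, $j-r\le i<j$, and sum over $j\ge r$. By Lemma \ref{l-path}(a) we may
replace $F(X_i)-a_i$ by $F(X_j)-a_j$, at a total cost $r^{-1}+o(1)$. Up to
$O(\beta)+o(1)$, the first expression in the statement is thus
\[
\E\Bigl[Y\sum_{j\ge r}\pi_j\,\frac{\varsigma(S_j-S_{j-r})}{\lambda D_j}\Bigr],
\qquad\text{where } D_j\ge r/C .
\]
If $z=-\varsigma(S_j-S_{j-r})>0$, then
$\pi_jz=\pi_{j-r}ze^{-|\beta|z}\le\pi_{j-r}/|\beta|$. So the last display is at
least $-C/(r|\beta|)\ge-C|\beta|$. For the second inequality use the sites $X_i$,
$j\le i<j+r$, in the same way.
\end{proof}

\begin{proposition}\label{p-flat}
Let $\bar S_j=\sum_{i<j}(\zeta(X_i)-\alpha(c))$. Then $\bar S_T/T\to0$ in
probability. If $m\ne0$, also $\max_{j\le T}|\bar S_j|/T\to0$ in probability.
\end{proposition}

\begin{proof}
Take constant levels $a_i=a\in I\setminus\{c\}$. Let $\varsigma$ be the sign of
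$a-c$, and take $\beta$ of that sign. Fix $\delta>0$, and put
\[
\tau=\sqrt{nT},\quad M=\sum_xv(x)\zeta(x),\quad
z=\frac{\varsigma(M+\Psi)-\delta T}{\tau},\quad
f=\varsigma\tau\log(1+e^z),\quad Y=\frac{e^z}{1+e^z}.
\]
We have $n\ll\tau\ll T$. The function $Y$ is $o(1)$-stable, and $M/T\to0$ in
probability by \eqref{inner}.

\smallskip\noindent{\bf Step 1.} By Taylor's formula,
\[
\nabla_xf=Y\,(v(x)+\nabla_x\Psi)+O\bigl((v(x)^2+l(x)^2)/\tau\bigr).
\]
The contribution of the remainder to \eqref{statF} is at most
\[
\frac{Cn}\tau+\frac C\tau\Bigl(\E\sum_xl(x)^3\Bigr)^{1/2}
\Bigl(\E\sum_{j\le T}\D F(X_j)^2\Bigr)^{1/2}=o(1).
\]
So \eqref{statF}, \eqref{dPsi} and Lemma \ref{l-path}(c) give
\begin{equation}\label{step1}
\E\Bigl[Y\sum_j\pi_jF(X_j)\Bigr]=\E[YF(0)]+O(\beta)+o(1).
\end{equation}

\smallskip\noindent{\bf Step 2.} We show that $\E[YF(0)]=c\,\E Y+o(1)$. Run the
stationary process $(\eta_t)$ from $\eta$, keeping $\xi$, $k$ and the path fixed.
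Let $Y_t,M_t,\Psi_t$ be the corresponding variables. The number of jumps from a
site up to time $t$ is dominated by a Poisson variable. Hence
$\E|M_t-M_0|\le C_tn$. For the same reason
$\eta_t-\eta_0=\sum_i\partial_iH_i$, with currents satisfying
$\E H_i(x)^2\le C_t$. Restricting these to $U_K$ and using Lemma \ref{l-kv},
\begin{equation}\label{slow}
\E(\Psi_t-\Psi_0)^2\le\lambda^2\,\E\max_{j\le T}
\Bigl|\sum_{i<j}(\eta_t-\eta_0)(X_i)\Bigr|^2
\le C_t\frac{T|U_K|}{V_n}\le C_tK^{d+1}T=o(\tau^2).
\end{equation}
Thus $\E|Y_t-Y_0|\to0$ for each $t$. By \eqref{defF} and stationarity,
\[
\E[YF(0)]=\E[Yg_0]+o(1)
=\E\Bigl[Y_0\,\frac1t\int_0^tg(\eta_s(0))\,ds\Bigr]+o(1).
\]
By ergodicity the time average tends to $c$ in $L^1$ as $t\to\infty$. This proves
the claim.

\smallskip\noindent{\bf Step 3.} Let $m\ne0$. On $\{\varsigma\Psi\le\delta T/2\}$
we have $Y\to0$ in probability. On the complement,
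$\sum_{j<r}\pi_j\to0$ in probability, since $\max_{j<r}|S_j|/T\to0$ by
\eqref{inner}. So the restriction $j\ge r$ in Lemma \ref{l-max} can be dropped:
\begin{equation}\label{step3}
\varsigma\,\E\Bigl[Y\sum_j\pi_j(F(X_j)-a)\Bigr]\ge-C|\beta|-o(1).
\end{equation}
If $m=0$, apply Lemma \ref{l-stein} to $W=Y$ and the sites $X_0,\dots,X_{T-1}$.
With Lemma \ref{l-path}(b) it gives $\E[Y(F(X_T)-a)]=\E[YS_T/D]+o(1)$. The ratio
$S_T/D$ is bounded, and $Y\to0$ in probability on $\{\varsigma S_T<0\}$. So
\eqref{step3} holds in this case too.

Steps 1--3 yield $|a-c|\,\E Y\le C|\beta|+o(1)$. Now $Y\ge1/2$ when
$|M|\le\delta T$ and $\varsigma\Psi\ge2\delta T$. For $m\ne0$ we have
$\varsigma\Psi\ge\max_j\varsigma S_j$, and the right side does not depend on
$\beta$. Letting $\beta\to0$ gives $\P(\max_j\varsigma S_j\ge2\delta T)\to0$. For
$m=0$ we get $\P(\varsigma S_T\ge2\delta T)\to0$. Finally let $\delta\to0$, and
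let $a\to c$ from both sides.
\end{proof}

\subsection{Absence of oscillations}\label{ss-osc}
Proposition \ref{p-flat} determines the mean density along the path. It remains
to exclude oscillations on shorter scales.

\begin{proof}[Proof of Proposition \ref{p-const} when $m=0$]
Extend $g$ by $0$ to the negative integers, and put
$\tilde g(j)=(g(j)-\theta g(j-1))/(1-\theta)$. Then
$\E\tilde g(j-\xi(0))=g(j)$. For a large finite set $B\not\ni0$, the function
\[
W=1+\|\tilde g\|_\infty+\frac1{|B|}\sum_{y\in B}\tilde g(\zeta(X_J+y))
\]
is $C/|B|$-stable. Lemma \ref{l-stein} with levels $c$, Lemma \ref{l-path}(b) and
Proposition \ref{p-flat} give
\[
\E[W(F(X_J)-c)]=\E[W\bar S_T/D]+O(1/|B|)+o(1)=O(1/|B|)+o(1).
\]
By \eqref{defF} the left side equals
$|B|^{-1}\sum_{y\in B}\E[g_{X_J}g_{X_J+y}]-c^2$, which tends to
$\bar\mu(\Phi^2)-c^2$. Letting $|B|\to\infty$ shows that $\Phi$ has variance
zero.
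\end{proof}

\begin{proof}[Proof of Proposition \ref{p-const} when $m\ne0$]
We touch the graph of $\bar S$ from above with a convex function centred at $J$,
whose slopes stay in a small asymmetric interval. Let
$\chi(z)=(z\wedge1)\vee(-2)$. Fix a small $\eps>0$, a small $\beta>0$ and an
integer $L\ge r(\beta)^2$, and use the levels
\[
a_i=c+\eps\,\chi((i-J)/L).
\]
Define $\Theta\ge0$ on $\Z$ by $\Theta(0)=0$ and
$\Theta(i+1)-\Theta(i)=R(c+\eps\chi(i/L))-R(c)$. Then $\pi_j$ is proportional to
$\exp(\beta\lambda(\bar S_j-\Theta(j-J)))$. Draw $J^*$ according to $\pi$, and
put $\zz=\chi((J^*-J)/L)$, so that $a_{J^*}=c+\eps\zz$.

\smallskip\noindent{\bf Step 1.} The function $\Theta$ grows linearly at
$\pm\infty$. By Proposition \ref{p-flat}, $(J^*-J)/T\to0$ in probability. Hence
$r\le J^*\le T-r$ with probability $1-o(1)$, and Lemma \ref{l-max} with $Y=1$
gives $\E F(X_{J^*})=\E a_{J^*}+O(\beta)+o(1)$. On the other hand, \eqref{statF}
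with $f=\Psi$ and \eqref{dPsi} give $\E F(X_{J^*})=c+O(\beta)+o(1)$. Therefore
\begin{equation}\label{mom1}
\eps\,\E\zz=O(\beta)+o(1).
\end{equation}

\smallskip\noindent{\bf Step 2.} Put
$\Xi(i)=(\beta\lambda)^{-1}\log\sum_j\exp(\beta\lambda(\bar S_j-\Theta(j-i)))$.
By Proposition \ref{p-flat}, $\Xi(0)/T$ and $\Xi(T)/T$ tend to $0$ in
probability. The increments of $\Xi$ are bounded, and
\[
\Xi(J)-\Xi(J-1)=-\frac1{\beta\lambda}\log\sum_j\pi_j\,
e^{-\beta\lambda(R(a_j)-R(c))}=\sum_j\pi_j\,(R(a_j)-R(c))+O(\beta).
\]
The average of the left side over $J$ telescopes. Hence
\begin{equation}\label{mom2}
\E R(c+\eps\zz)=R(c)+O(\beta)+o(1).
\end{equation}

\smallskip\noindent{\bf Step 3.} Let $\hat\Phi$ be the average of $g_{X_i}$ over
$|i-J|\le3L$; this is defined with probability $1-o(1)$. We claim that for each
$\delta>0$,
\begin{equation}\label{contact}
\lim_{L\to\infty}\limsup_{n\to\infty}
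\P\bigl(-2<\zz<1,\ |\hat\Phi-a_{J^*}|\ge\delta\bigr)=0 .
\end{equation}
On this event $|J^*-J|\le2L$. By the definition of $\pi$,
\[
\P\bigl(|J^*-J|\le2L,\ S_{J^*}<\max S-\sqrt L\bigr)\le(4L+1)e^{-\beta\sqrt L}.
\]
Outside this exceptional event, compare $S_{J^*}$ with $S_{J^*\pm L'}$, where
$L'=\lfloor\delta'L\rfloor$ and $\delta'>0$ is small. For large $L$ we find an
index $j$ with $|j-J|\le2L$ and $|\hat\Phi-a_j|\ge\delta$, namely $j=J^*$, such
that
\begin{equation}\label{means}
\frac1{L'}\sum_{j\le i<j+L'}\zeta(X_i)\le\alpha(a_j)+C\delta',\qquad
\frac1{L'}\sum_{j-L'\le i<j}\zeta(X_i)\ge\alpha(a_j)-C\delta' .
\end{equation}
For given $\xi$, the existence of such an index is a closed condition on
$(\eta(X_{J+i}))_{|i|\le3L}\in\bar\N^{6L+1}$. As $n\to\infty$, this vector
converges in law to the values of a $\bar\mu$-configuration along an independent
$q$-walk. So it suffices to bound the probability of the condition under this
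limit law.

There we use Proposition \ref{p-finetti} and the law of large numbers as
$L\to\infty$. We have $\hat\Phi\to\Phi$ in probability. If $\Phi<\vfi_c$, both
averages in \eqref{means} tend to $\alpha(\Phi)$, uniformly in $j$. This forces
$|R(\Phi)-R(a_j)|\le C\delta'$, which for small $\delta'$ is incompatible with
$|\hat\Phi-a_j|\ge\delta$. If $\Phi=\vfi_c$, the averages eventually exceed
$\alpha(a)$ for any fixed $a\in(c+\eps,\vfi_c)$. Then the first inequality in
\eqref{means} fails for small $\delta'$. This proves \eqref{contact}.

\smallskip\noindent{\bf Step 4.} Take a limit point in law of $(\zz,\hat\Phi)$ as
$n\to\infty$, then $L\to\infty$, then $\beta\to0$. We obtain a pair
$(\zz_\eps,\Phi)$, where $\zz_\eps\in[-2,1]$ and $\Phi$ has the same law as under
$\bar\mu$. By \eqref{mom1}, \eqref{mom2} and \eqref{contact},
\[
\E\zz_\eps=0,\qquad\E R(c+\eps\zz_\eps)=R(c),\qquad
\Phi=c+\eps\zz_\eps\ \text{ on }\{-2<\zz_\eps<1\}.
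\]
By \eqref{nonaffine} there is a least $h\ge2$ with $R^{(h)}(c)\ne0$. Taylor's
formula gives $\E\zz_\eps^h=O(\eps)$. Moreover, as $\eps\to0$,
\[
\P(\zz_\eps\notin\{-2,0,1\})\le\P(0<|\Phi-c|\le2\eps)\longrightarrow0 .
\]
With $P_+=\P(\zz_\eps=1)$ and $P_-=\P(\zz_\eps=-2)$, it follows that
$P_+-2P_-\to0$ and $P_++(-2)^hP_-\to0$. Since $(-2)^h\ne-2$, both $P_+$ and $P_-$
tend to $0$. Hence $\P(\Phi=c)\ge\P(\zz_\eps=0)\to1$.
\end{proof}

\subsection{Proof of Proposition \ref{p-upstream} for $d\ge2$}
We show that $\mathcal E_N\to0$ for $N=\lfloor\lambda T/4\rfloor$.

\smallskip\noindent{\bf Step 1.} For a fixed large $K'$, consider the sites $x$
such that $|x+tm|\le K'\sqrt N$ for some $t\in[N,(2-1/K')N]$. Their
$\omega_N$-mass is close to $1$. On these sites \eqref{llt} bounds from below, by
a constant depending on $K'$, both $\bar u_N(x)V_N/N$ and $V_N\P(X_J=x)$ (for the
unconditioned path). Also $\omega_N\le C/V_N$ and $s_n=o(N/V_N)$. Consequently,
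for each $\delta>0$ and all $E\subset\Zd$,
\begin{equation}\label{contig}
\omega_N(\bar u_N\le s_n)\to0,\qquad
\omega_N(E)\le\delta+C_\delta\,\P(X_J\in E)+o(1).
\end{equation}
Fix $L$, and put $B_y=y+\{-L,\dots,L\}^d$. Let $\Delta(y)$ be the largest total
variation distance on $\mathcal F_\Lambda$ between $A_z$ and $A_{z'}$, for
$z,z'\in B_y$. By \eqref{contig} and \eqref{pathsmall},
$\sum_y\omega_N(y)\Delta(y)\to0$, and $B_y\subset\Lambda$ outside a set of
$\omega_N$-mass $o(1)$. By \eqref{contig} and Propositions \ref{p-finetti} and
\ref{p-const},
\begin{equation}\label{blocks}
\lim_{L\to\infty}\limsup_{n\to\infty}
\sum_y\omega_N(y)\,\mu(|\bar g_{B_y}-c|)=0 .
\end{equation}

\smallskip\noindent{\bf Step 2.} Let $\Lambda_y=\{\bar u_N>\bar u_N(y)\}$ and
$B'_y=B_y\setminus\Lambda_y$. A cube of side $L$ contains at most $\sqrt L$ sites
$y$ with $|B'_y|\le\sqrt L$. Indeed, if $y$ maximizes $\bar u_N$ among these
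sites, they all belong to $B'_y$. A fixed translation changes $\omega_N$ by
$o(1)$ in total variation. So these sites have $\omega_N$-mass at most
$L^{-1/2}+o(1)$.

Consider any other $y$ with $\bar u_N(y)>s_n$ and $B_y\subset\Lambda$. Then
$\Lambda_y\subset\Lambda$. Let $f$ be $\mathcal F_{\Lambda_y}$-measurable with
$|f|\le1$. For $z\in B'_y$ we have $\mu(g_zf)=A_z(f)$. Since $y\in B'_y$,
\[
|\mu((g_y-c)f)|\le C\Delta(y)+\mu(|\bar g_{B'_y}-\bar g_{B_y}|)
+\mu(|\bar g_{B_y}-c|).
\]
Over pairs of distinct sites of $B_y$, $\mu(g_zg_{z'})$ varies by at most
$C\Delta(y)$. As in \eqref{cauchy}, the middle term is thus at most
$C(L^{-1/2}+\Delta(y))^{1/2}$. Take the supremum over $f$ and average with
respect to $\omega_N$. Letting $n\to\infty$ and then $L\to\infty$, \eqref{blocks}
gives $\mathcal E_N\to0$. \qed

\subsection{Proof of Proposition \ref{p-upstream} for $d=1$}\label{ss-one}
Only the choices in Subsection \ref{ss-path} change. By symmetry let $m>0$. Now
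$V_n=n$, and $G(x)\to1/m$ as $x\to-\infty$. By Proposition \ref{p-entropy},
$\sigma(\{G>s\})<\infty$ for each $s>0$. So we can let $s_n\to0$ and
$K\to\infty$ so slowly that $\Lambda=\{G>s_n\}$ contains $(-\infty,-mn/4]$ and
\[
K^4\sum_{x\le-mn/2}\hh(x)\longrightarrow0 .
\]
This implies \eqref{small}. Take $\lambda=1/m$ and $X_j=X_0-j$, and condition
only on $X_0\in U_{K-1}$. Then the path stays in $\Lambda$, and \eqref{pathsmall}
holds however large $T$ is. We choose $T$ so large that $T/n\to\infty$ and
\eqref{inner} holds. This needs no assumption on $\mu$.

Lemma \ref{l-kv} is replaced by the identity
$\sum_{i<j}\partial_1H(X_i)=H(X_0+1)-H(X_j+1)$. It gives Lemma \ref{l-path}(b),
and the bound $C_tT=o(\tau^2)$ in \eqref{slow}. Finally \eqref{contig} holds:
given $X_0$, the site $X_J$ is uniform on an interval of length $T$ that carries
all but $o(1)$ of the mass of $\omega_N$. The rest of the proof is unchanged.
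\qed

\section{Condensation}\label{s-cond}

When $\rho_c<\infty$, a large periodic system with density above $\rho_c$ looks
locally like $\nu_{\vfi_c}$ \cite{GSS}. That result relies on the explicit form
of the stationary law. Theorem \ref{th:main} shows that $\rho_c$ bounds the bulk
density however the system is driven at its boundary.

\begin{corollary}
Assume \eqref{rates} and $\rho_c<\infty$.
\begin{itemize}
\item[(a)] If $\mu\in\mathcal I$ satisfies \eqref{dens}, then $\mu(\eta(x))$ does
not depend on $x$ and is at most $\rho_c$. Equality holds only for
$\mu=\nu_{\vfi_c}$.
\item[(b)] Let $B_n\uparrow\Zd$ be finite sets. Let $\mu_n$ be probability
measures with $\sup_{n,x}\mu_n(\eta(x))<\infty$, such that $\mu_n(\L f)=0$ for all
bounded $f$ depending only on the sites of $B_n$. Then $(\mu_n)$ is tight. Each
limit point is a mixture of the $\nu_\vfi$, and has density at most $\rho_c$.
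\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from Theorem \ref{th:main}, since $R$ is strictly increasing. In
(b), tightness follows from the moment bound. A limit point $\mu$ satisfies
$\mu(\L f)=0$ for all bounded cylinder functions, and satisfies \eqref{dens} by
Fatou's lemma.
\end{proof}

\begin{example}
The rates $g(n)=1+b/n$ for $n\ge1$, with $b>1$ \cite{Ev}.
\end{example}
Here $\vfi_c=1$ and $Z_1<\infty$. For $b>2$ one has $\rho_c=1/(b-2)$ \cite{GSS}.
On $\Z$, for any kernel as in Section \ref{s-model}, the extremal invariant
measures are exactly the $\nu_\vfi$, $0\le\vfi\le1$. For $b>2$ and any $d$, these
are exactly the extremal invariant measures with bounded density.

\begin{example}
The rates $g(n)=1+b/n^\gamma$ for $n\ge1$, with $b>0$ and $0<\gamma<1$.
\end{example}
The weights $1/g(n)!$ decay as a stretched exponential, so $\rho_c<\infty$. Both
conclusions of Example 1 hold for all $b>0$.

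\section{Appendix: Random walk estimates}\label{s-app}

Consider a finitely supported step law with mean $\mathsf m$, such that the
differences of points of its support generate $\Zd$. This covers the reversed
$p$-walk, since $p(0)>0$, and the $q$-walk of Subsection \ref{ss-path}. Let $P_k$
be the law after $k$ steps. The local limit theorem \cite[Section 22]{BR} gives,
for each $K$, a constant $c_K>0$ such that for large $k$
\begin{equation}\label{llt}
c_K\,k^{-d/2}\,1_{\{|x-k\mathsf m|\le K\sqrt k\}}\le P_k(x)\le
\frac{C\,k^{-d/2}}{1+|x-k\mathsf m|^2/k}.
\end{equation}
The bounds involving $V_n$ follow by summing over times of order $n$. At a given
site, of order $n$ such times contribute if $\mathsf m=0$, and of order $\sqrt n$
otherwise.

The next lemma is a form of the Kipnis--Varadhan bound \cite{KV}. We prove it by
the decomposition of \cite{LZ}.

\begin{lemma}\label{l-kv}
Let $(X_j)$ be a $q$-walk with $\P(X_0=x)\le\rho$ for all $x$. For
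$H\in\ell^2(\Zd)$ and each coordinate difference $\partial$,
\[
\E\max_{j\le T}\Bigl|\sum_{i<j}\partial H(X_i)\Bigr|^2\le C\rho\,T\,\|H\|_2^2 .
\]
\end{lemma}

\begin{proof}
It suffices to prove this with $\rho=1$ for the two-sided walk started from
counting measure. This walk is stationary, and its reversal has kernel $q^*$, the
adjoint of $q$. Put $\mathcal A=2-q-q^*$. For $u\in\ell^2$,
\begin{align*}
\mathcal Au(X_i)={}&[u(X_{i+1})-qu(X_i)]+[u(X_{i-1})-q^*u(X_i)]\\
&-[u(X_{i+1})-u(X_i)]+[u(X_i)-u(X_{i-1})].
\end{align*}
Each bracket has squared $L^2$ norm at most $\langle u,\mathcal Au\rangle$. The
first brackets are martingale increments, the second ones are martingale
increments in reversed time, and the last two telescope. By Doob's inequality,
\[
\E\max_{j\le T}\Bigl|\sum_{i<j}\mathcal Au(X_i)\Bigr|^2
\le CT\langle u,\mathcal Au\rangle .
\]
The Fourier symbol of $\mathcal A$ is at least $|\vartheta|^2/C$ for
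$\vartheta\in[-\pi,\pi]^d$. So $u_\eps=(\eps+\mathcal A)^{-1}\partial H$ satisfies
$\langle u_\eps,\mathcal Au_\eps\rangle\le C\|H\|_2^2$, and
$\mathcal Au_\eps\to\partial H$ in $\ell^2$ as $\eps\to0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABBS} G. Amir, C. Bahadoran, O. Busani, E. Saada. Invariant measures for
multilane exclusion process. arXiv:2105.12974.
\bibitem{An} E. D. Andjel. Invariant measures for the zero range process.
\emph{Ann. Probab.} 10 (1982), 525--547.
\bibitem{BR} R. N. Bhattacharya, R. Ranga Rao. \emph{Normal Approximation and
Asymptotic Expansions}. Wiley, 1976.
\bibitem{BL} M. Bramson, T. M. Liggett. Exclusion processes in higher dimensions:
stationary measures and convergence. \emph{Ann. Probab.} 33 (2005).
\bibitem{BLM} M. Bramson, T. M. Liggett, T. Mountford. Characterization of
stationary measures for one-dimensional exclusion processes. \emph{Ann. Probab.}
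30 (2002).
\bibitem{BX} T. C. Brown, A. Xia. Stein's method and birth-death processes.
\emph{Ann. Probab.} 29 (2001).
\bibitem{CL} M. G. Crandall, P.-L. Lions. Viscosity solutions of Hamilton--Jacobi
equations. \emph{Trans. Amer. Math. Soc.} 277 (1983).
\bibitem{Ev} M. R. Evans. Phase transitions in one-dimensional nonequilibrium
systems. \emph{Braz. J. Phys.} 30 (2000).
\bibitem{FGS} L. Fajfrov\'a, T. Gobron, E. Saada. Invariant measures of mass
migration processes. \emph{Electron. J. Probab.} 21 (2016), no. 60.
arXiv:1507.00778.
\bibitem{Ge} H.-O. Georgii. \emph{Canonical Gibbs Measures}. Lecture Notes in
Math. 760, Springer, 1979.
\bibitem{GSS} S. Grosskinsky, G. M. Sch\"utz, H. Spohn. Condensation in the zero
range process: stationary and dynamical properties. \emph{J. Stat. Phys.} 113
(2003).
\bibitem{Ho} R. Holley. Free energy in a Markovian model of a lattice spin
system. \emph{Comm. Math. Phys.} 23 (1971).
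\bibitem{HS} R. Holley, D. Stroock. In one and two dimensions, every stationary
measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.}
55 (1977).
\bibitem{KV} C. Kipnis, S. R. S. Varadhan. Central limit theorem for additive
functionals of reversible Markov processes and applications to simple exclusions.
\emph{Comm. Math. Phys.} 104 (1986).
\bibitem{Kr} R. Kraaij. Stationary product measures for conservative particle
systems and ergodicity criteria. \emph{Electron. J. Probab.} 18 (2013), no. 88.
\bibitem{Li} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{LZ} T. J. Lyons, W. Zheng. A crossing estimate for the canonical process
on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).
\bibitem{RCG} T. Rafferty, P. Chleboun, S. Grosskinsky. Monotonicity and
condensation in homogeneous stochastic particle systems. arXiv:1505.02049.
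\bibitem{Se} S. Sethuraman. On extremal measures for conservative particle
systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37 (2001), 139--154.
\bibitem{Sp} F. Spitzer. Interaction of Markov processes. \emph{Adv. Math.} 5
(1970).
\end{thebibliography}
\end{document}
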